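\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hh}{\mathbb{H}^2}
\newcommand{\M}{\mathcal{M}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\PSL}{\mathrm{PSL}_2(\R)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Self-linking and the geometry of pseudo-Anosov flows]{Counting closed orbits by self-linking, and the geometry of pseudo-Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A pseudo-Anosov flow on a rational homology sphere has positive helicity if the self-linking number of its long closed orbits is at least a positive multiple of their length squared. We prove that every transitive flow of this kind is geometric: after a time change it is locally the geodesic flow of the hyperbolic plane, with cone angle $p\pi$ along each $p$-pronged orbit. If $V$ is the largest volume of such a structure, then the number of closed orbits with self-linking at most $K$ is $e^{(1+o(1))\sqrt{VK}}$. Every transitive pseudo-Anosov flow acquires positive helicity after surgery on finitely many orbits. We also obtain a sharp inequality between entropy and helicity, and lower bounds on Seifert volume.
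\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main question}
Sapir \cite{Sap16} counted the mapping class group orbits of curves with at most $K$ self-intersections on a surface. She placed the logarithm of their number between multiples of $\sqrt K$ and $\sqrt K\log K$, and Aougab and Souto \cite{AS18} removed the factor $\log K$. Both papers start from hyperbolic geometry and use it to count. We show that in dimension three the counting problem produces a geometry, on manifolds where none was given.

Intersection numbers of geodesics are linking numbers. If two closed geodesics are lifted to the unit tangent bundle with both orientations, the resulting links have linking number equal, up to sign, to the intersection number. So Sapir's problem has a counterpart for flows.

Let $M$ be a closed, connected, oriented 3-manifold with $H_1(M;\Q)=0$, and let $\varphi$ be a transitive pseudo-Anosov flow on $M$. Closed orbits are always primitive, and $l(\gamma)$ is the period of $\gamma$. Push $\gamma$ off itself inside its weak stable leaf. The \textbf{self-linking number} $\slk(\gamma)\in\Q$ is the linking number of $\gamma$ with the push-off, divided by the number of times that the push-off runs around $\gamma$. Let
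\[
 N(K)=\#\{\gamma \mid \slk(\gamma)\le K\}.
\]

\begin{ques}\label{ques:Main}
How fast does $N(K)$ grow, and what determines the rate?
\end{ques}

\begin{defi}
The flow $\varphi$ has \textbf{positive helicity} if there is a $c>0$ so that $\slk(\gamma)\ge c\,l(\gamma)^2$ for all but finitely many closed orbits $\gamma$.
\end{defi}

This depends only on the oriented orbits. It says that every invariant measure links itself positively (Lemma \ref{lem:Form}). Ghys calls a flow \emph{right-handed} if any two invariant measures link positively \cite{Ghy09}, so right-handed flows have positive helicity. Apart from a borderline case, the condition is necessary for $N(K)$ to be finite (Section \ref{sec:Finite}).

\subsection{Main results}
Give $T^1\Hh$ its Sasaki metric, which is locally Thurston's $\widetilde{\mathrm{SL}}_2$ geometry. Reflection in a geodesic of $\Hh$ acts on $T^1\Hh$ as a rotation by $\pi$ about an orbit of the geodesic flow. Divide a tube around this orbit by the rotation, and let $\mathcal T_p$ be the $p$-fold cyclic cover of the quotient, branched along the orbit. Then $\mathcal T_2$ is the tube itself. In general $\mathcal T_p$ has cone angle $p\pi$, and it inherits the geodesic flow and its two weak foliations.

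\begin{defi}
A \textbf{cone structure} for $\varphi$ is an atlas on $M$ with values in the models $\mathcal T_p$, $p\ge2$, whose transition maps are locally induced by isometries of $\Hh$. We require the charts to send the oriented orbits and the weak foliations of $\varphi$ to those of the geodesic flow. The \textbf{Liouville measure} of the structure is the transverse measure $|d\omega|$, where $\omega$ is the contact form of the geodesic flow.
\end{defi}

\begin{theorem}\label{thm:Geometry}
Every transitive pseudo-Anosov flow $\varphi$ of positive helicity has a cone structure. Among its cone structures there is one of largest volume.
\end{theorem}

We write $V(\varphi)$ for this largest volume. It answers Question \ref{ques:Main}.

\begin{theorem}\label{thm:Count}
If $\varphi$ has positive helicity, then
\[
 \lim_{K\to\infty}\frac{\log N(K)}{\sqrt K}=\sqrt{V(\varphi)}.
\]
\end{theorem}

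Theorem \ref{thm:Geometry} has a classical linear analogue. If some cohomology class is positive on all invariant measures, then a pseudo-Anosov flow is a suspension \cite{Fri82}, and so it has a singular Sol structure. Here positivity of a quadratic form gives a singular $\widetilde{\mathrm{SL}}_2$ structure.

The hypothesis holds for many flows, including flows on many hyperbolic manifolds.

\begin{theorem}\label{thm:Surgery}
\begin{enumerate}
\item Every transitive pseudo-Anosov flow on a closed oriented 3-manifold can be changed, by Fried surgery on finitely many closed orbits, into a flow of positive helicity on a rational homology sphere.
\item Let $\kappa$ be a hyperbolic fibered knot in an integer homology sphere $Y$, with stretch factor $\lambda$. There is a $C>0$ so that for all rational $r$ with $0<|r|<1/C$, the suspension flow extends to a pseudo-Anosov flow $\varphi_r$ on the $r$-surgery $Y_r$. It has positive helicity for one of the two orientations of $Y_r$, and
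\[
 \frac{(\log\lambda)^2}{|r|^{-1}+C}\le V(\varphi_r)\le\frac{(\log\lambda)^2}{|r|^{-1}-C}.
\]
\end{enumerate}
\end{theorem}

\subsection{Other results of interest}
Let $\mu$ be a finite invariant measure that gives no mass to closed orbits. Let $h(\mu)$ be its entropy, scaled to be linear in $\mu$. Its helicity $\Lk(\mu,\mu)$ is the limit of $t_n^2\slk(\gamma_n)$, where $t_n\gamma_n$ are weighted closed orbits converging to $\mu$.

\begin{theorem}\label{thm:Inequality}
If $\varphi$ has positive helicity, then
\[
 h(\mu)^2\le V(\varphi)\Lk(\mu,\mu).
\]
Equality holds exactly when the transverse measure of $\mu$ is a multiple of the Liouville measure of a cone structure of volume $V(\varphi)$.
\end{theorem}

Most of the orbits counted by $N(K)$ are close to such measures (Proposition \ref{prop:Typical}).

Brooks and Goldman \cite{BG84} showed that the representations of $\pi_1M$ into the identity component of the isometry group of $\widetilde{\mathrm{SL}}_2$ have finitely many volumes. The largest absolute value is the Seifert volume $SV(M)$.

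\begin{cor}\label{cor:Seifert}
Suppose $\varphi$ has positive helicity and transversely orientable foliations. Then $V(\varphi)$ is the absolute volume of a representation $\pi_1M\to\widetilde{\mathrm{SL}}_2(\R)$. In particular, $V(\varphi)$ lies in a finite set that depends only on $M$, and
\[
 0<V(\varphi)\le SV(M).
\]
\end{cor}

So a manifold of zero Seifert volume carries no transitive right-handed pseudo-Anosov flow with transversely orientable foliations.

\section{Background and idea of proof}

\subsection{Prior work on Question \ref{ques:Main}}
Helicity was interpreted as an average linking number by Arnold \cite{Arn86}. Contreras \cite{Con95} and Coles and Sharp \cite{CS21} found the average linking of closed orbits of hyperbolic flows, when the orbits are ordered by period. Ordering them by self-linking is a nonlinear problem, because the measure that describes a typical orbit is not known in advance.

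Dehornoy \cite{Deh17} proved that geodesic flows of hyperbolic triangle orbifolds are left-handed. Marty \cite{Mar23} extended the linking number to invariant measures of transitive Anosov flows, and used it to show that skew flows are orbit equivalent to Reeb flows. His result is the closest predecessor of Theorem \ref{thm:Geometry}. In both, linking with a measure becomes the new time. Our choice of measure makes the resulting structure locally homogeneous.

\subsection{Complementary results on geometric structures}
Thurston \cite[Chapter 4]{Thu80} found transversely hyperbolic foliations on fillings of the figure-eight knot from real solutions of the gluing equations. Danciger \cite{Dan14} treated all punctured torus bundles. For knots whose Alexander polynomial has a simple positive root, representations of small surgeries into $\PSL$ arise by deforming a reducible representation \cite{HPS01,Gao22}. This overlaps with Corollary \ref{cor:Seifert} in the setting of Theorem \ref{thm:Surgery}(2). Theorem \ref{thm:Geometry} needs no triangulation and no structure to deform.

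For a numerical comparison, $\pm1$ surgery on the figure-eight knot is the unit tangent bundle of the $(2,3,7)$ orbifold. Its volume is $4\pi^2/42\approx0.940$, while $(\log\lambda)^2\approx0.926$.

\subsection{When $N(K)$ is finite}\label{sec:Finite}
Positive helicity makes $N(K)$ finite, since there are finitely many closed orbits of bounded period. If some invariant measure has negative helicity, then the closed orbits approximating it have $\slk\to-\infty$ by Lemma \ref{lem:Form}. In that case $N(K)$ is infinite for every $K$. The only case that we leave open is the one where the least helicity is exactly zero.

\subsection{Further questions}
We prove existence of cone structures, and make no claim about uniqueness.

\begin{ques}
Is the cone structure of largest volume unique? What is the growth of $N(K)$ when the least helicity is zero and $N(K)$ is finite?
\end{ques}

\subsection{Notation}
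See \cite[Section 2]{Tsa22} for pseudo-Anosov flows and Fried surgery. A \textbf{leaf} is a weak stable or weak unstable leaf. Orbits in one stable leaf are forward asymptotic. A leaf contains at most one closed orbit, and it is a plane if it contains none.

Every point is the center of a \textbf{chart} $P\times(-1,1)$, in which the orbits are the interval fibers. The transverse polygon $P$ consists of $2p$ quadrants, where $p$ is the number of prongs at the point. We orient transversals so that the flow crosses them positively. Chains have real coefficients.

\subsection{Idea of proof of Theorems \ref{thm:Geometry} and \ref{thm:Count}}
There are four steps.

\subsubsection{Linking numbers from words}
We express linking numbers through a bounded kernel on the symbolic space of a Markov partition (Section \ref{sec:Words}). This is in the spirit of computations on templates \cite{BW83,Deh17}.

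\subsubsection{An extremal measure}
We maximize $h(\mu)-\frac12\Lk(\mu,\mu)$. A maximizer is the equilibrium state of the potential given by linking with itself (Section \ref{sec:Extremal}).

\subsubsection{Liouville's equation}
An equilibrium state is locally a product, up to a density. For our measure, the logarithm of that density is the mass of a rectangle. This is the equation $A_{US}=e^A$, and its solution gives charts into $\PSL$ (Section \ref{sec:Structure}).

This step has several antecedents. Katok \cite{Kat82} and Foulon \cite{Fou01} proved rigidity for smooth flows whose contact volume has maximal entropy. Bonahon \cite{Bon88} recognized Liouville currents by an identity on boxes. Starr \cite{Sta09} derived Liouville's equation for permutations weighted by their inversions.

\subsubsection{Counting}
The maximum of $h^2/\Lk$ is the largest volume (Section \ref{sec:Volume}), and large deviations for closed orbits give the count (Section \ref{sec:Count}).

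\section{Words and linking numbers}\label{sec:Words}

\subsection{The symbolic model}
By work of Ratner and Brunella, $\varphi$ has a Markov partition \cite{Bru95,Iak24}. We use it in the following form. There are transverse rectangles $R_i=[0,1]^2$ with positively oriented coordinates $(u,s)$. Horizontal segments lie in unstable leaves and vertical segments lie in stable leaves. The indices $i$ are the vertices of a finite, strongly connected directed graph that is not a single cycle. An edge $e$ from $i$ to $j$ comes with a column and a row,
\[
 C_e=I_e\times[0,1]\subset R_i,\qquad D_e=[0,1]\times J_e\subset R_j.
\]
The flow carries $C_e$ onto $D_e$ and sweeps out a \textbf{box} on the way. The columns tile the rectangles, so do the rows, and the boxes tile $M$.

Let $\Sigma$ be the space of bi-infinite edge paths $x=(x_n)$, with shift $\sigma$. Each $x$ is the itinerary of one point $\pi(x)=(u(x),s(x))\in C_{x_0}$, and $\pi$ is continuous. The coordinate $u(x)$ depends only on the future $x^+=x_0x_1\cdots$, and $s(x)$ depends only on the past. The futures starting at a given vertex are totally ordered from left to right by a relation $\prec$: we compare their nested columns at the first place where they differ. Cylinders are intervals for $\prec$.

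Let $Z$ be the union of the side faces of the boxes. It is compact and path connected, and it lies in finitely many leaves. Orbits outside these leaves have a unique itinerary. We call a closed orbit \textbf{interior} if it lies outside them. All but finitely many closed orbits are interior, and we identify them with all but finitely many periodic orbits of $\sigma$.

Let $\M$ be the cone of finite $\sigma$-invariant measures, with the weak topology, and let $|\mu|$ be the mass of $\mu$. Write $[\gamma]$ for the counting measure on a periodic orbit, and $|\gamma|$ for its mass. Then $|\gamma|$ is comparable to $l(\gamma)$. Entropy $h$, extended linearly to $\M$, is additive and upper semicontinuous. The multiples of the measures $[\gamma]$ are dense in $\M$, even after finitely many orbits are discarded \cite{Sig74}.

Each $\mu\in\M$ gives a flow-invariant transverse measure on $M$, which we also call $\mu$. If $\mu$ has no atoms, then by Poincar\'e recurrence it gives no mass to any single future or past. So it gives no mass to any leaf.

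\subsection{The linking kernel}
Let $x\in\Sigma$, where $x_0=e$ runs from $i$ to $j$. Put $u=u(x)$ and $u'=u(\sigma x)$. The endpoints of $\{u\}\times[0,1]$ flow through the box of $e$ to the endpoints of $\{u'\}\times J_e$. Continue from the lower endpoint down to $(u',0)$, and from the upper endpoint up to $(u',1)$. Let $b(x)$ be half the sum of these two paths. It lies in one stable leaf.

Fix $z_0\in Z$. For each $i$, fix a chain in $Z$ with boundary $\frac12(0,0)+\frac12(0,1)-z_0$, where the corners are those of $R_i$. Add to it half the sum of the horizontal paths from $(0,0)$ to $(u,0)$ and from $(0,1)$ to $(u,1)$, and call the result $t(x)$. Then
\[
 c(x)=t(x)+b(x)-t(\sigma x)
\]
is a cycle that depends only on $x^+$.

Let $\eta(e,e')$ be $1$ if $D_{e'}$ lies above $D_e$ in the same rectangle, $-1$ if it lies below $D_e$, and $0$ otherwise.

\begin{lem}\label{lem:Kernel}
There are numbers $a(e,e',e'')$ so that the function
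\[
 k(x,y)=a(x_0,y_{-1},y_0)+\tfrac12\,\eta(x_0,y_{-1})\,\mathbf 1\big[y^+\prec(\sigma x)^+\big]
\]
satisfies
\begin{equation}\label{eq:Kernel}
 \lk(c(x),\delta)=\sum_{y\in\delta}k(x,y)
\end{equation}
for every interior closed orbit $\delta$ disjoint from $c(x)$.
\end{lem}

\begin{proof}
Let $c_e$ be the cycle built like $c(x)$, but starting from the endpoint of $I_e$ that flows to $u'=0$. It lies in $Z$. The set $M\setminus Z$ consists of the open boxes and the open rectangles $\operatorname{int}(D_{e'}\cap C_{e''})$ that join them. So the class of $\delta$ in $H_1(M\setminus Z;\R)$ is a linear function of the numbers of times that it crosses these rectangles. This gives numbers $a$ with
\[
 \lk(c_e,\delta)=\sum_{y\in\delta}a(e,y_{-1},y_0).
\]

Let $Q^+$ and $Q^-$ be the parts of $[0,u']\times[0,1]\subset R_j$ above and below $D_e$. The cycles $c(x)-c_e$ and $\frac12(\partial Q^+-\partial Q^-)$ differ by the boundary of a chain in the two unstable side faces of the box of $e$. The orbit $\delta$ misses those faces and crosses $Q^\pm$ positively. Counting these crossings gives the second term of $k$.
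\end{proof}

For $\mu,\nu\in\M$, define
\[
 \psi^\mu(x)=\int k(x,y)\,d\mu(y),\qquad \Lk(\nu,\mu)=\int\psi^\mu\,d\nu .
\]

\begin{lem}\label{lem:Form}
The form $\Lk$ is continuous and symmetric on $\M\times\M$. For distinct interior closed orbits,
\[
 \Lk([\gamma],[\delta])=\lk(\gamma,\delta),\qquad \Lk([\gamma],[\gamma])=\slk(\gamma).
\]
The flow has positive helicity if and only if $\Lk(\mu,\mu)>0$ for all $\mu\neq0$.
\end{lem}

\begin{proof}
The cycle $\sum_{x\in\gamma}c(x)=\sum_{x\in\gamma}b(x)$ is half the boundary of a neighborhood of $\gamma$ in its stable leaf, with the whole boundary oriented along the flow. Its linking number with $\gamma$ is $\slk(\gamma)$. Its linking number with $\delta$ is $\lk(\gamma,\delta)$, since $\delta$ misses that leaf. Each of these $c(x)$ misses all interior closed orbits, so \eqref{eq:Kernel} gives both formulas.

The kernel $k$ is bounded, and it is continuous off the set
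\[
 \{(x,y)\mid y^+=(\sigma x)^+,\ y_{-1}\ne x_0\}.
\]
The images of this set under the powers of $\sigma\times\sigma$ are disjoint. So it is null for every product of invariant measures, and $\Lk$ is continuous. Symmetry follows from the density of periodic measures. The last statement follows from the same density and the compactness of $\{|\mu|=1\}$.
\end{proof}

For a function $f$ on $\Sigma$, write $f_n=\sum_{m=0}^{n-1}f\circ\sigma^m$. We say that $f$ has \textbf{bounded distortion} if $|f_n(x)-f_n(x')|$ is bounded over all $n$ and all $x,x'$ that agree in places $0,\dots,n-1$.

\begin{lem}\label{lem:Distortion}
For every $\mu\in\M$, the function $\psi^\mu$ has bounded distortion. If $\mu$ has no atoms, then $\psi^\mu$ is continuous.
\end{lem}

\begin{proof}
Let $x,x'$ agree in places $0,\dots,n-1$, and let $0\le m<n$. Let $E_m$ be the set of $y$ whose future begins with $x_{m+1}\cdots x_{n-1}$ and for which $y_{-1}\ne x_m$. Since cylinders are intervals,
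\[
 |\psi^\mu(\sigma^mx)-\psi^\mu(\sigma^mx')|\le\tfrac12\mu(E_m).
\]
The past of a point of $\sigma^{n-m-1}E_m$, read backwards, agrees with $x_{n-1}x_{n-2}\cdots$ for exactly $n-m-1$ steps. So these sets are disjoint, and $\sum_m\mu(E_m)\le|\mu|$. Continuity follows from dominated convergence, because single futures are null.
\end{proof}

\section{Extremal measures}\label{sec:Extremal}

From here through Section \ref{sec:Count}, $\varphi$ has positive helicity. Let
\[
 F(\mu)=h(\mu)-\tfrac12\Lk(\mu,\mu).
\]
This function is upper semicontinuous on $\M$, and it tends to $-\infty$ as $|\mu|\to\infty$. So it has a maximum. We call the maximizers \textbf{extremal}. Maximizing along each ray shows that
\begin{equation}\label{eq:V}
 V:=2\max F=\max_{\mu\ne0}\frac{h(\mu)^2}{\Lk(\mu,\mu)}>0 .
\end{equation}
Let $\mu$ be extremal. Differentiate $F(\mu+t\nu)$ at $t=0^+$ and $F(t\mu)$ at $t=1$. By the symmetry of $\Lk$, we get
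\begin{equation}\label{eq:Euler}
 h(\nu)\le\int\psi^\mu d\nu\quad\text{for all }\nu\in\M,\qquad h(\mu)=\int\psi^\mu d\mu=V.
\end{equation}

\begin{lem}\label{lem:Atoms}
An extremal measure $\mu$ has no atoms.
\end{lem}

\begin{proof}
We first show that $\int\psi^\mu d[\delta]>0$ for every periodic orbit $\delta$ of $\sigma$. If not, the integral is zero by \eqref{eq:Euler}. Choose distinct closed edge paths $w,w'$ with the same length $n$ and the same initial vertex, where $w$ is a power of the cycle of $\delta$. Concatenate independent blocks, each equal to $w'$ with probability $\epsilon$ and to $w$ otherwise. The sum of the $n$ shifts of this law is a measure $\nu\in\M$ with $h(\nu)\ge\epsilon\log(1/\epsilon)$.

By Lemma \ref{lem:Distortion}, the sum of $\psi^\mu$ over a run of consecutive blocks $w$ is bounded, whatever the length of the run. Maximal runs and blocks $w'$ each occur with frequency at most $\epsilon$. So $\int\psi^\mu d\nu=O(\epsilon)$. For small $\epsilon$ this contradicts \eqref{eq:Euler}.

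If $\mu$ had an atom, then $\mu=t[\delta]+\mu'$ with $t>0$ and $\mu'\in\M$. We would get
\[
 h(\mu)=h(\mu')\le\int\psi^\mu d\mu'<\int\psi^\mu d\mu,
\]
which again contradicts \eqref{eq:Euler}.
\end{proof}

So $\psi^\mu$ is continuous, and the following theorem applies to it. The theorem is usually stated for mixing shifts. The irreducible case follows by passing to a power of $\sigma$.

\begin{theorem}[Bowen \cite{Bow74}, Walters \cite{Wal01}]\label{thm:BW}
Let $f$ be a continuous function of $x^+$ with bounded distortion. Suppose $h(\nu)\le\int f\,d\nu$ for all $\nu\in\M$, with equality for some $\mu\ne0$. Then equality holds only for multiples of $\mu$, and $\mu$ is ergodic with full support. Moreover, there is a finite measure $m$ on the space of futures, equivalent to the projection of $\mu$, so that
\[
 m(\sigma E)=\int_Ee^f\,dm
\]
for every Borel set $E$ of futures with a common first edge.
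\end{theorem}

In particular, if $\mu$ is extremal, then
\begin{equation}\label{eq:Positive}
 \int\psi^\mu d\nu>0\quad\text{for all nonzero }\nu\in\M .
\end{equation}
Indeed, the integral exceeds $h(\nu)$ unless $\nu$ is a multiple of $\mu$, and it equals $V$ when $\nu=\mu$.

\section{From an extremal measure to a cone structure}\label{sec:Structure}

\begin{prop}\label{prop:Structure}
Every extremal measure is the Liouville measure of a cone structure.
\end{prop}

\subsection{Idea of proof}
The group $\PSL$ has three left-invariant forms $\omega,\omega^u,\omega^s$. We build substitutes for them that need no smoothness. Linking with $\mu$ gives a function $\alpha$ on paths, which plays the role of $\int\omega$. Theorem \ref{thm:BW} gives measures $m^u,m^s$ along the leaves, similar to those of Margulis \cite{Mar70}, which play the roles of $|\omega^u|,|\omega^s|$. We show that $\mu$ is their product. We then compute all three in local coordinates.

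\subsection{A primitive of the measure}
A \textbf{leafwise arc} is a path in one leaf, continuous for the topology of the leaf. A \textbf{polygonal} chain is a finite combination of leafwise arcs. In a chart, each point $z$ is reached from the center by a path $\xi(z)$ that follows an unstable prong, then a stable segment, then an orbit. The path $\xi(z)$ depends continuously on $z$.

\begin{lem}\label{lem:Alpha}
Let $\mu\in\M$ have no atoms. Choose distinct interior closed orbits $\delta_n$ with $t_n[\delta_n]\to\mu$. There is a linear function $\alpha$ on polygonal chains, additive under concatenation, with the following properties.
\begin{enumerate}
\item For every polygonal cycle $c$, we have $\alpha(c)=\lim t_n\lk(c,\delta_n)$.
\item If the cycle $c$ lies in a chart and projects to $\bar c\subset P$, then
\[
 \alpha(c)=\int_P\operatorname{wind}(\bar c,z)\,d\mu(z).
\]
\item The function $\alpha$ is continuous on continuous families of leafwise arcs.
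\end{enumerate}
\end{lem}

\begin{proof}
A polygonal cycle $c$ meets only finitely many closed orbits. Let $\Lambda(c)$ be the limit in (1), if it exists. If $c$ lies in a chart, then $\lk(c,\delta_n)$ is the sum of the winding numbers of $\bar c$ about the points of $\delta_n\cap P$. The winding number is locally constant off finitely many leaves, which are $\mu$-null. It is bounded by the number of arcs in $c$, as one sees by intersecting $\bar c$ with a stable ray. So $\Lambda(c)$ exists and is given by the integral in (2).

A general polygonal cycle bounds a singular 2-chain, because $H_1(M;\R)=0$. Subdivide that chain finely. Replace each edge that is not leafwise by a short polygonal path with the same endpoints. This shows that
\begin{equation}\label{eq:Small}
 \text{every polygonal cycle is a combination of arbitrarily small ones.}
\end{equation}
So $\Lambda(c)$ always exists.

Next, let $c_n\to c$ be polygonal loops with a fixed number of arcs, converging arc by arc. Subdivide so that each arc of $c$ lies in a chart. Join corresponding vertices of $c$ and $c_n$ by paths of at most three arcs that shrink to points. Then $c_n-c$ is the sum of a fixed number of loops, each lying in a chart and having at most eight arcs. Their winding numbers are bounded, and they tend to zero off the leaves that contain $c$. So $\Lambda(c_n)\to\Lambda(c)$.

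Finally, take a partition of unity $\{\chi_a\}$ subordinate to finitely many charts. For $z$ in the chart $a$, let $\zeta_a(z)$ be a fixed polygonal path from $z_0$ to the center of that chart, followed by $\xi(z)$. Put $\zeta(z)=\sum_a\chi_a(z)\zeta_a(z)$. For an arc $c$ from $z$ to $z'$, define
\[
 \alpha(c)=\Lambda\big(\zeta(z)+c-\zeta(z')\big)=\sum_{a,b}\chi_a(z)\chi_b(z')\,\Lambda\big(\zeta_a(z)+c-\zeta_b(z')\big).
\]
The first expression shows that $\alpha=\Lambda$ on cycles. The second gives (3).
\end{proof}

By (1), $\alpha$ vanishes on cycles that bound inside a leaf. By (1) and \eqref{eq:Kernel}, we have $\alpha(c(x))=\psi^\mu(x)$. Also, for any continuous $f\colon M\to\R$, we may add $f(z')-f(z)$ to $\alpha(c)$ without affecting (1)--(3).

For the rest of this section $\mu$ is extremal. Let $T(x)$ be the value of $\alpha$ on the orbit segment from $\pi(x)$ to $\pi(\sigma x)$. Let $v(x)$ be half the sum of the vertical paths from $(u(x),0)$ and $(u(x),1)$ to $\pi(x)$. The orbit segment is homologous to $b(x)+v(\sigma x)-v(x)$ in its stable leaf. Therefore
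\begin{equation}\label{eq:Cohomologous}
 T=\psi^\mu+\theta\circ\sigma-\theta,
\end{equation}
where $\theta(x)=\alpha(t(x)+v(x))$ is continuous.

\begin{lem}\label{lem:Time}
We can choose $\alpha$, and change the time of $\varphi$, so that $\alpha$ assigns to each orbit segment its duration.
\end{lem}

\begin{proof}
Let $\beta(z,t)$ be the value of $\alpha$ on the orbit segment from $z$ to $\varphi_tz$. By \eqref{eq:Positive} and \eqref{eq:Cohomologous}, the continuous function $T$ has positive integral for every invariant probability measure. So $T_n\to\infty$ uniformly, and there is a $t_0>0$ with $\beta(z,t_0)>0$ for all $z$. Put $f(z)=t_0^{-1}\int_0^{t_0}\beta(z,t)\,dt$. Since $\beta$ is an additive cocycle,
\[
 \beta(z,t)+f(\varphi_tz)-f(z)=\frac1{t_0}\int_0^t\beta(\varphi_{t'}z,t_0)\,dt' .
\]
The integrand is continuous and positive. Modify $\alpha$ by $f$, and use this integral as the new time.
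\end{proof}

We fix these choices from now on.

\subsection{Measures along the leaves}
An \textbf{unstable segment} is a compact arc in an unstable leaf that is topologically transverse to the orbits. A \textbf{stable holonomy} is a homeomorphism $H\colon I\to I'$ of unstable segments, together with a continuous family of arcs $c_z$ from $z$ to $H(z)$ in stable leaves. Stable segments and unstable holonomies are defined in the same way.

\begin{lem}\label{lem:Leafwise}
There are finite, nonatomic measures of full support, $m^u$ on all unstable segments and $m^s$ on all stable segments, so that
\begin{equation}\label{eq:Holonomy}
 m^u(HE)=\int_Ee^{\alpha(c_z)}\,dm^u(z),\qquad m^s(HE)=\int_Ee^{-\alpha(c_z)}\,dm^s(z)
\end{equation}
for all stable holonomies and all unstable holonomies $H$, respectively.
\end{lem}

\begin{proof}
\textbf{Step 1.} Flow $I_e\times\{0\}$ through the box of $e$, and then slide down to the bottom side of $R_j$. We call this stable holonomy \emph{elementary}. Let $T^+(x)$ be the value of $\alpha$ on its arc starting at $(u(x),0)$, where $e=x_0$. This is a continuous function of $x^+$. It differs from $T$, and hence from $\psi^\mu$, by the coboundary of a continuous function. So Theorem \ref{thm:BW} applies to $T^+$.

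Off a countable set, $u$ identifies futures with points on the bottom sides of the rectangles. We get a nonatomic measure $m^u$ of full support on the bottom sides. It satisfies \eqref{eq:Holonomy} for elementary holonomies, and so for all compositions of these and their inverses.

\textbf{Step 2.} Let $H$ be any stable holonomy between subsegments of bottom sides. Since $\mu$ is ergodic with full support, $m^u$-almost every point $z$ has a dense forward orbit. This property depends only on the stable leaf $L$ of $z$, so $H$ and $H^{-1}$ preserve it. Such a leaf $L$ is a plane. It contains no stable side face of a box, because orbits in those faces stay in $Z$. So each vertical segment in $L$ has a unique future.

Every orbit in $L$ meets the interior of a rectangle. Thus the flow saturations of the open vertical segments in $L$ form an open cover of $L$. Suppose two of them overlap. The overlap contains an orbit that misses $Z$, since only countably many orbits of $L$ meet $Z$. Both segments occur on the itinerary of this orbit. So elementary holonomies carry the bottom endpoint of one to the bottom endpoint of the other.

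As $L$ is connected, $H(z)=H'(z)$ for some composition $H'$ as in Step 1. As $L$ is simply connected, $\alpha$ has the same value on the arcs of $H$ and $H'$ at $z$. There are countably many such $H'$. Splitting $E$ according to $H'$ proves \eqref{eq:Holonomy} for $H$.

\textbf{Step 3.} The boxes are closed products, finite in number, and they cover $M$. So every unstable segment splits into finitely many pieces, each of which flows into a rectangle. Each piece then has a stable holonomy into a bottom side, and we define $m^u$ on it by \eqref{eq:Holonomy}. By Step 2, this does not depend on the choices, and \eqref{eq:Holonomy} holds in general.

For $m^s$, use the left sides, the pasts and $\sigma^{-1}$. The potential is $-\alpha$ evaluated on the arcs of the backward elementary holonomies. It differs from $T\circ\sigma^{-1}$ by the coboundary of a continuous function, so the same argument applies.
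\end{proof}

Let $Q$ be a transverse rectangle with positively oriented product coordinates $(u,s)$. Let $I$ and $J$ be the horizontal and vertical segments through a base point $(0,0)$, which may lie on $\partial Q$. We write $z\to z'$ for a horizontal or vertical path in $Q$.

\begin{lem}\label{lem:Product}
After multiplying $m^s$ by a constant, we have on every such $Q$
\[
 d\mu=\exp\Big(\alpha\big((u,0)\to(u,s)\big)-\alpha\big((0,s)\to(u,s)\big)\Big)\,dm^u_I(u)\,dm^s_J(s).
\]
\end{lem}

\begin{proof}
Call the right side $m_Q$. By \eqref{eq:Holonomy}, it does not depend on the base point. Suppose we flow $Q$ to another rectangle, moving $(u,s)$ for time $t(u,s)$. Then the factor $e^{\alpha((u,0)\to(u,s))}dm^u_I$ is multiplied by $e^{t(u,s)}$, and the remaining factor is multiplied by $e^{-t(u,s)}$. So the measures $m_Q$ form a flow-invariant transverse measure. It gives no mass to leaves, so it comes from an element of $\M$.

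The projection of this element to the futures is absolutely continuous with respect to that of $\mu$. By ergodicity, the two projections are proportional. An invariant measure is determined by its projection, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Structure}}
\textbf{Step 1: Liouville's equation.} Keep the rectangle $Q$, and introduce the coordinates
\[
 U=\int_0^ue^{-\alpha((0,0)\to(u',0))}\,dm^u_I(u'),\qquad S=\int_0^se^{\alpha((0,0)\to(0,s'))}\,dm^s_J(s').
\]
These are continuous and strictly increasing in $u$ and $s$. Shrink $Q$ so that it lies in a chart and $|US|<1$. Let $A$ be the value of $\alpha$ on the loop
\[
 (0,0)\to(u,0)\to(u,s)\to(0,s)\to(0,0).
\]
Lemma \ref{lem:Product} says that $d\mu=e^A\,dU\,dS$. Lemma \ref{lem:Alpha}(2) says that $A$ is the signed mass enclosed by the loop. Therefore
\[
 A(U,S)=\int_0^U\!\!\int_0^Se^{A}.
\]
This equation has at most one bounded solution. Indeed, iterating it bounds the difference of two solutions by $C^{n+1}|US|^n/(n!)^2$ for all $n$. Substitution shows that the solution is
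\[
 A=-2\log(1-US/2).
\]

\textbf{Step 2: Charts.} Let $z$ be a point near the base point, on the local orbit of $(u,s)$. Let $\tau(z)$ be the value of $\alpha$ on the path $(0,0)\to(u,0)\to(u,s)$ followed by the orbit segment to $z$. By Lemmas \ref{lem:Alpha}(3) and \ref{lem:Time}, $(U,S,\tau)$ are topological coordinates in which the flow translates $\tau$.

Along a stable arc, $\alpha$ is the change in $\tau$. Along an unstable arc, it is the change in $\tau-A$. By \eqref{eq:Holonomy},
\[
 m^u=e^\tau|dU|,\qquad m^s=e^{A-\tau}|dS| .
\]

Identify $T^1\Hh$ with $\PSL$, and put
\[
 \bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad n(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},\quad a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\quad \iota=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Right multiplication by $a_t$ is the geodesic flow, and right multiplication by $\bar n$ and $n$ gives the horocycle flows. The isometries of $\Hh$ act by $g\mapsto g_0g$ and $g\mapsto g_0\iota g\iota$, with $g_0\in\PSL$. Define left-invariant forms by
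\[
 g^{-1}dg=\begin{pmatrix}\omega/2&\omega^s/2\\ \omega^u&-\omega/2\end{pmatrix}.
\]
Here $\omega$ is the contact form, and $|\omega\wedge d\omega|$ is the Sasaki volume. Our chart is
\[
 \Phi(U,S,\tau)=\bar n(U)\;n\Big(\frac S{2-US}\Big)\;a_\tau .
\]
Multiplying out gives
\[
 \Phi^*\omega=d\tau-\frac{\partial A}{\partial U}\,dU,\qquad\Phi^*\omega^u=e^\tau dU,\qquad\Phi^*\omega^s=e^{A-\tau}dS .
\]
So $\Phi$ is a local homeomorphism that matches the flows and the foliations. It sends $\alpha$, $m^u$ and $m^s$ to $\int\omega$, $|\omega^u|$ and $|\omega^s|$. Since $\Phi^*d\omega=e^A\,dU\wedge dS$, it sends $\mu$ to $|d\omega|$.

\textbf{Step 3: Transition maps.} Step 2 gives a chart around each point that is not on a singular orbit. Let $\Theta$ be a transition map. It commutes with the flow. The horocycles are the leafwise curves along which $\int\omega$ vanishes identically, so $\Theta$ preserves them. It also preserves their lengths. Thus, for small $x$ and $y$,
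\[
 \Theta(g\bar n(x))=\Theta(g)\bar n(\pm x),\qquad\Theta(gn(y))=\Theta(g)n(\pm y).
\]
The two signs are locally constant, and they agree because $\Theta$ preserves orientation. Every element near the identity is a product $\bar n(x)n(y)a_t$. So $\Theta$ is locally $g\mapsto g_0g$ or $g\mapsto g_0\iota g\iota$.

\textbf{Step 4: Singular orbits.} Take a transverse polygon centered on a $p$-pronged orbit. The unstable prongs cut it into $p$ rectangles, each with the center on its bottom side. Step 2 identifies a flow neighborhood of each with a neighborhood of the origin in $\{S\ge0\}$. On the face shared by two adjacent pieces, the coordinates $\tau$ agree and the coordinates $U$ differ by sign. Now
\[
 \Phi(-U,-S,\tau)=\iota\,\Phi(U,S,\tau)\,\iota,
\]
and conjugation by $\iota$ is the rotation by $\pi$ about the orbit $\{a_t\}$. So $p$ half-tubes are glued in a cycle by this rotation. This is the model $\mathcal T_p$. Away from the singular orbit, the resulting chart matches $\alpha$, $m^u$ and $m^s$ with those of the model, so Step 3 applies to it too. \qed

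\section{Volume}\label{sec:Volume}

\begin{lem}\label{lem:Volume}
Let $\mu$ be the Liouville measure of any cone structure for $\varphi$, and let $v$ be its volume. Then $h(\mu)=\Lk(\mu,\mu)=v$.
\end{lem}

\begin{proof}
The measure $\mu$ gives no mass to leaves, so it is a nonatomic element of $\M$. Let $T(x)$ now be the time that the geodesic flow takes from $\pi(x)$ to $\pi(\sigma x)$. Then $T$ is continuous and $\int T\,d\mu=v$.

The form $\omega$ is closed on leaves, so it can be integrated over polygonal chains. Take $\alpha$ from Lemma \ref{lem:Alpha}. By Stokes' theorem, $\alpha(c)=\pm\int_c\omega$ for small cycles, where the sign compares $\omega\wedge d\omega$ with the orientation of $M$. By \eqref{eq:Small}, this holds for all polygonal cycles. For an interior closed orbit it says that
\[
 \Lk([\gamma],\mu)=\pm\int T\,d[\gamma].
\]
By continuity, $\Lk(\mu,\mu)=\pm v$. Positive helicity forces the sign to be $+$.

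The measure of the cylinder $[x_0\cdots x_{n-1}]$ is comparable to the $|\omega^u|$-length of its horizontal segment through $\pi(x)$. This segment flows onto a full horizontal segment of a rectangle, whose length is bounded above and below. The time taken is $T_n(x)+o(n)$, uniformly, because $T$ is continuous. Flowing for time $t$ multiplies $|\omega^u|$ by $e^t$. So
\[
 -\log\mu[x_0\cdots x_{n-1}]=T_n(x)+o(n).
\]
Integrating and dividing by $n$ gives $h(\mu)=\int T\,d\mu=v$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:Geometry} and \ref{thm:Inequality}]
By Lemma \ref{lem:Volume}, the Liouville measure of a cone structure of volume $v$ has $F(\mu)=v/2$. So $v\le V$, with equality exactly when $\mu$ is extremal. Extremal measures exist, and by Proposition \ref{prop:Structure} each of them is a Liouville measure. This proves Theorem \ref{thm:Geometry}, with $V(\varphi)=V$.

An invariant measure of $\varphi$ with no mass on closed orbits corresponds to a unique element of $\M$. The entropies agree by Abramov's formula, and the helicities agree by Lemma \ref{lem:Form}. So Theorem \ref{thm:Inequality} is \eqref{eq:V}, together with the fact that the ratio there is largest exactly on the multiples of extremal measures.
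\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Seifert}]
Choose the charts so that $U$ increases in the direction of the transverse orientation. Then all transition maps are left multiplications. Every $p$ is even, and $\mathcal T_p$ is a $p/2$-fold branched cover of a tube in $\PSL$. So the charts continue to a developing map on the universal cover of $M$. It lifts to a map into $\widetilde{\mathrm{SL}}_2(\R)$ that is equivariant for a representation $\rho$ into that group.

The volume of $\rho$ is the integral over $M$ of the pullback of the volume form by any piecewise smooth equivariant map. The developing map is a local isometry off the singular orbits, so this integral is $\pm V(\varphi)$. The rest follows from \cite{BG84}.
\end{proof}

\section{Proof of Theorem \ref{thm:Count}}\label{sec:Count}

Let $\M_1\subset\M$ be the set of probability measures. For $\mathcal A\subset\M_1$, let $P_n(\mathcal A)$ be the number of periodic orbits with $|\gamma|\le n$ and $[\gamma]/|\gamma|\in\mathcal A$. The large deviation principle for periodic orbits \cite{Kif94} gives
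\begin{align}
 \limsup\tfrac1n\log P_n(\mathcal A)&\le\sup\nolimits_{\mathcal A}h&&\text{if $\mathcal A$ is closed,}\label{eq:Upper}\\
 \liminf\tfrac1n\log P_n(\mathcal A)&\ge\sup\nolimits_{\mathcal A}h&&\text{if $\mathcal A$ is open.}\label{eq:Lower}
\end{align}
Write $q(\nu)=\Lk(\nu,\nu)$. This is continuous and positive on $\M_1$, and interior closed orbits satisfy
\[
 \slk(\gamma)=|\gamma|^2\,q\big([\gamma]/|\gamma|\big).
\]
Let $N_{\mathcal A}(K)$ count the interior closed orbits with $\slk(\gamma)\le K$ and $[\gamma]/|\gamma|\in\mathcal A$.

\begin{proof}[Proof of Theorem \ref{thm:Count}]
Let $\mathcal A$ be closed and let $\epsilon>0$. Cover $\mathcal A$ by finitely many closed sets of the form $\mathcal A\cap\{b\le q\le(1+\epsilon)b\}$. An orbit counted in such a set has $|\gamma|\le\sqrt{K/b}$. Apply \eqref{eq:Upper} to each set, and let $\epsilon\to0$. We get
\begin{equation}\label{eq:Closed}
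 \limsup_{K\to\infty}\frac{\log N_{\mathcal A}(K)}{\sqrt K}\le\max_{\mathcal A}\frac h{\sqrt q}.
\end{equation}
For $\mathcal A=\M_1$, the right side is $\sqrt V$ by \eqref{eq:V}.

Conversely, let $\nu\in\M_1$ be a normalized extremal measure, and put $b=(1+\epsilon)q(\nu)$. Every interior closed orbit with $[\gamma]/|\gamma|\in\{q<b\}$ and $|\gamma|\le\sqrt{K/b}$ has $\slk(\gamma)\le K$. By \eqref{eq:Lower},
\[
 \liminf_{K\to\infty}\frac{\log N(K)}{\sqrt K}\ge\frac{h(\nu)}{\sqrt b}=\sqrt{\frac V{1+\epsilon}} .
\]
Since $V=V(\varphi)$, the theorem follows.
\end{proof}

\begin{prop}\label{prop:Typical}
Let $\mathcal U\subset\M_1$ be an open set that contains the normalized Liouville measures of all cone structures of volume $V(\varphi)$. Then there is a $c>0$ so that $N_{\mathcal U}(K)\ge(1-e^{-c\sqrt K})N(K)$ for all large $K$.
\end{prop}

\begin{proof}
The function $h/\sqrt q$ is upper semicontinuous, so its maximum on $\M_1\setminus\mathcal U$ is less than $\sqrt V$. Now use \eqref{eq:Closed} and Theorem \ref{thm:Count}.
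\end{proof}

\section{Proof of Theorem \ref{thm:Surgery}}

We recall three facts about surgery \cite{Fri83,Bru95,Tsa22}.
\begin{itemize}
\item A transitive pseudo-Anosov flow has a Birkhoff section. Blowing up its boundary orbits gives a compact manifold $X$, on which the flow is the suspension of a pseudo-Anosov map.
\item Each boundary torus of $X$ carries a degeneracy locus. Filling along slopes that meet these loci at least twice gives a transitive pseudo-Anosov flow. We call such slopes \emph{admissible}.
\item Non-admissible slopes accumulate only at the degeneracy slope, which differs from the boundary slope of the fiber. So all slopes in a punctured neighborhood of that boundary slope are admissible.
\end{itemize}
Let $\deg\gamma$ be the intersection number of a closed orbit in the interior of $X$ with the fiber. In any fixed admissible filling, $l(\gamma)$ is comparable to $\deg\gamma$. If the filling is a rational homology sphere, then Lemma \ref{lem:Form} and the boundedness of $k$ give
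\begin{equation}\label{eq:Quadratic}
 |\slk(\gamma)|\le C(\deg\gamma)^2 .
\end{equation}

\subsection{Knots}
The linking number of $\gamma$ with $\kappa$ is $\deg\gamma$. So the surgery formula for linking numbers gives
\[
 \slk_{Y_r}(\gamma)=\slk_Y(\gamma)-\frac{(\deg\gamma)^2}r .
\]
Applying \eqref{eq:Quadratic} to one admissible $r\neq0$, we find a $C$ with $|\slk_Y(\gamma)|\le C(\deg\gamma)^2$. Enlarge $C$ so that all slopes with $0<|r|<1/C$ are admissible. Reverse the orientation of $Y_r$ if $r>0$. Then
\[
 |r|^{-1}-C\le\frac{\slk_{Y_r}(\gamma)}{(\deg\gamma)^2}\le|r|^{-1}+C,
\]
so $\varphi_r$ has positive helicity. There are $\lambda^{n+o(n)}$ closed orbits of degree at most $n$. Comparing this with Theorem \ref{thm:Count} gives the bounds in part (2).

\subsection{General flows}
The closed orbits of a pseudo-Anosov suspension span $H_1(X;\Q)$. Indeed, they generate the dual of the cone over a fibered face \cite{Fri79,Fri82}, and that cone contains no line. So after blowing up finitely many more orbits, we may assume that $H_1(\partial X;\Q)\to H_1(X;\Q)$ is onto.

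The kernel of this map is Lagrangian. So we can choose one slope on each torus in such a way that the slopes span a complement to the kernel. This is an open condition. We may therefore take the slopes to be admissible, and different from the boundary slopes of the fiber. The filling $M_0$ is then a rational homology sphere with a pseudo-Anosov flow.

Let $\Gamma_1,\dots,\Gamma_n\subset M_0$ be the cores. Let $\mathfrak m_i$ be the meridian of $\Gamma_i$, and let $\mathfrak l_i$ be the rational longitude with $\lk(\mathfrak l_i,\Gamma_i)=0$. For $r\in\Q^n$, let $B_r$ be the symmetric matrix with diagonal entries $r_i$ and other entries $\lk(\Gamma_i,\Gamma_j)$. Put $\mathbf v(\gamma)=(\lk(\gamma,\Gamma_i))_i$. If $B_r$ is invertible, then filling along the slopes $r_i\mathfrak m_i+\mathfrak l_i$ gives a rational homology sphere $M_r$, and
\[
 \slk_{M_r}(\gamma)=\slk_{M_0}(\gamma)-\mathbf v(\gamma)^{\mathsf T}B_r^{-1}\,\mathbf v(\gamma).
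\]

Write the boundary of the fiber as $\sum_iw_i(r_i^*\mathfrak m_i+\mathfrak l_i)$, where all $w_i\ne0$. Then $B_{r^*}w=0$ and $\deg\gamma=w\cdot\mathbf v(\gamma)$. Take $r_i=r_i^*-\epsilon$, where $\epsilon>0$ is small and rational. These slopes are admissible, and $B_r=B_{r^*}-\epsilon\,\mathrm{Id}$ is invertible. If $\Pi$ is the orthogonal projection onto $\ker B_{r^*}$, then
\[
 -B_r^{-1}=\epsilon^{-1}\Pi+O(1).
\]
We have $\mathbf v^{\mathsf T}\Pi\,\mathbf v\ge(w\cdot\mathbf v)^2/|w|^2$. Also $|\mathbf v(\gamma)|=O(\deg\gamma)$, since the homology class of an orbit in the compact manifold $X$ grows at most linearly with its period. Together with \eqref{eq:Quadratic} for $M_0$, this gives
\[
 \slk_{M_r}(\gamma)\ge\Big(\frac1{\epsilon|w|^2}-C'\Big)(\deg\gamma)^2,
\]
where $C'$ does not depend on $\epsilon$ or $\gamma$. For small $\epsilon$, the flow on $M_r$ has positive helicity. This proves part (1). \qed

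\end{document}
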